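# Effective Mordell for non-split Cartan curves and the number of exceptional primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-CM elliptic curve over ℚ has non-surjective mod $p$ Galois representation for at most $C$ primes $p\equiv1\pmod 4$, where $C$ is absolute and effective. When the $j$-invariant is integral, the congruence condition can be dropped. The main step is an effective Mordell theorem, polynomial in the level, for an infinite family of non-split Cartan modular curves.

## 1. Introduction

Baran [Ba] determined the integral points of $X_{ns}^+(9)$ and so gave a solution of the class number one problem. The central question about the curves $X_{ns}^+(N)$ is Serre's uniformity question.

Call a prime $p$ *exceptional* for a non-CM elliptic curve $E/\mathbb Q$ if the mod $p$ representation is not surjective. Serre asked whether exceptional primes are bounded independently of $E$. If $p>37$ is exceptional, the image lies in the normalizer $C_p^+$ of a non-split Cartan subgroup $C_p$ [Se, Ma, BPR]. This defines a quadratic character $\chi_p$ with values in $C_p^+/C_p$. It is odd, since complex conjugation has eigenvalues $1$ and $-1$.

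### Previous results

Let $h$ denote the logarithmic Weil height.

* The rational points of $X_{ns}^+(N)$ have been determined at individual levels, for example $13$ [B+], $49$ [FL] and $121$ [Ja]. Lemos [Le] proved uniformity for curves with a rational cyclic isogeny.
* For general $E$, the known bounds depend on $E$. Improving a line of work begun by Masser and Wüstholz, Bisatt, Furio and Lombardo [BFL, Theorem 1.2] bound the index of the adelic image effectively by $O_\epsilon(\max(1,h(j_E))^{2+\epsilon})$. In particular
$$\prod_{p>37\text{ exceptional}}p\ \ll\ \max(1,h(j_E))^3. \tag{1}$$
So there are $O(\log h/\log\log h)$ exceptional primes for large $h=h(j_E)$.
* The integral points of $X_{ns}^+(p)$ are known for $7\le p<100$ (see [BBM]). For general $p$, Bajolet and Sha [BS] proved $h(j)\le\exp(O(p\log p))$.
* Turcas [Tu] deduces uniformity from the Bombieri–Lang conjecture. He also reports [Tu, §1.4] that on 7 December 2026 Alpöge announced proofs of Vojta's conjecture and of Serre uniformity, releasing statements without proofs. If confirmed, that announcement would supersede the theorems below. We do not use it.

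### New results

Let $\nu(E)$ be the number of primes $\ell\ge5$ for which $v_\ell(j_E-1728)$ is positive and odd. These are the primes $\ell\geq 5$ of Kodaira type III or III\*.

**Theorem A.** *There is an effective absolute constant $C$ such that, for every non-CM elliptic curve $E/\mathbb Q$:*

1. *$E$ has at most $C$ exceptional primes $p\equiv1\pmod4$;*
2. *$E$ has at most $C(1+\nu(E))$ exceptional primes in all;*
3. *if $j_E\in\mathbb Z$, then $E$ has at most $C$ exceptional primes in all.*

Thus all rational points of $X_{ns}^+(N)$ are CM once $N$ has more than $C$ distinct prime factors congruent to $1$ modulo $4$. All its integral points are CM once $N$ has more than $C$ distinct prime factors. To my knowledge, no bound independent of $E$ had been proved in any of these cases. Theorem A bounds the number of exceptional primes and not their size, so it does not settle Serre's question.

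Let $N$ be odd and squarefree, with $k$ prime factors. Then $\prod_{p\mid N}C_p^+/C_p=\{\pm1\}^k$. For a subgroup $U$ containing $(-1,\dots,-1)$, put
$$X_U(N)=X_{ns}(N)/U,\qquad W=\{\pm1\}^k/U .$$

**Theorem B.** *There is an effective absolute constant $c>0$ with the following property. If $\sum_{p\mid N}1/p\le c$ and $|W|\ge1/c$, then every non-cuspidal point $P\in X_U(N)(\mathbb Q)$ satisfies $h(j(P))\le N^{12}$.*

**Theorem C.** *For every prime $p\ge7$, the integral points of $X_{ns}^+(p)$ satisfy $h(j)\ll p^9$.*

All implied constants are absolute and effective.

### Method

Vojta's proof of the Mordell conjecture [Vo] shows that two large points of very different heights cannot have nearly the same direction in the Mordell–Weil group. It is ineffective because one needs a first large point.

We use a CM point $P_0$ on a companion curve as the first point. By Gross–Zagier and Kolyvagin, a Hecke operator aligns $P_0$ with any given rational point $P$. The point $P_0$ is not large, but we show that its height is within a constant factor of what the method needs. Applying Dyson's lemma at all the pairs $(wP_0,wP)$, $w\in W$, gains a factor $|W|$, which makes up the deficit.

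The use of a known point as an anchor, and of symmetries to strengthen it, goes back to Bombieri's Thue–Siegel principle [Bo, BPV]. Garcia-Fritz and Pasten [GP] also use automorphisms to obtain effective height bounds, but require their number to be large compared with the Mordell–Weil rank. Here $|W|$ may stay bounded while the rank grows.

## 2. Tools

We use Zhang's adelic line bundles [Zh], with real coefficients allowed. We write $M(x)$ for the height of a point $x$. On a curve, if $s$ is a rational section of $M'$, then
$$M\cdot M'=M(\operatorname{div}s)-\sum_v\int\log\|s\|_v\,c_1(M)_v. \tag{2}$$
Intersection numbers of nef bundles are nonnegative. We also use the following results.

**(T1) Hodge index theorem** (Faltings, Hriljac; see [YZ]). If $M$ has degree $0$ on a curve, then $M^2\le-|M|^2$, with equality if all curvatures vanish. Here $|\cdot|^2=\langle\cdot,\cdot\rangle$ is the Néron–Tate height, and this fixes its normalization. In particular, the Cauchy–Schwarz inequality holds in degree $0$.

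**(T2) Canonical metrics on polydiscs.** Pull back a canonically metrized line bundle from an abelian variety to an open polydisc.

* At a finite place, the pullback has a frame of constant norm. Indeed, by Raynaud uniformization the polydisc maps into one coset of the kernel of reduction, where the metric is a model metric up to a constant.
* At the infinite place, it has a frame whose logarithmic norm is a fixed multiple of the Riemann form, evaluated at the displacement from the centre in the universal cover.

**(T3) Yuan's inequality** [Yu, Theorem 2.2]. If $A,B$ are nef adelic ℚ-line bundles on a projective surface over ℚ, then for sufficiently divisible $n\to\infty$,
$$\chi_{\sup}(n(A-B))\ge(A^3-3A^2B)\,n^3/6+o(n^3).$$
The nef adelic case follows from the ample hermitian case by approximating the metrics and adding the same small ample class to $A$ and $B$.

**(T4) Gross–Zagier and Kolyvagin.** Let $f$ be a newform of weight $2$ and trivial character, with abelian variety $A_f$ and coefficient field $K_f$. Suppose a ℚ-morphism from a modular curve to $A_f$ sends the cusps to torsion points and sends a rational CM point to a point of infinite order. Then $\dim_{K_f}A_f(\mathbb Q)\otimes\mathbb Q=1$. Indeed, [YZZ, Theorem 1.2] shows that $L(f,s)$ vanishes to order at most one at the centre, and then [GZ, KL] apply.

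## 3. The two curves

In §§3–8 we assume the hypotheses of Theorem B, with $c$ sufficiently small. Implied constants do not depend on $c$. In particular $k\ge2$, and all primes dividing $N$ are at least $11$. Put
$$\lambda=\log N,\qquad G=\mathrm{GL}_2(\mathbb Z/N)=\prod_{p\mid N}G_p,\qquad X=X_U(N).$$

Define $Y$ in the same way as $X$, with the same $U$, but using the Cartan subgroup $(\mathbb Z[\sqrt{-2}]/N)^\times$. This subgroup may be split at some primes. An elliptic curve with CM by $\mathbb Z[\sqrt{-2}]$ gives a point
$$P_0\in Y(\mathbb Q),\qquad j(P_0)=8000.$$
It is rational because $(-1,\dots,-1)\in U$.

Both curves are geometrically connected. The group $W$ acts on both over ℚ, and acts freely above $j\ne0,1728,\infty$. Let $m$ and $m_Y$ be the degrees of $j$ on $X$ and $Y$. These degrees bound the genera, and
$$|W|\le m\le N^2,\qquad m\le m_Y\ll N^2,\qquad \lambda\ge\log|W|.$$
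Thus $m$ and $\lambda$ are large when $c$ is small.

We map each curve to its Jacobian tensored with ℚ by $x\mapsto x-j^*(\infty)/\deg j$, and keep the letter $x$ for the image. This map is $W$-equivariant. It sends the cusps to $0$, by Manin–Drinfeld.

Call an irreducible representation $\rho$ of $\mathrm{PGL}_2(\mathbb F_p)$ *generic* if it has dimension $p\pm1$ and is not isomorphic to its quadratic twist. Exactly five irreducible representations are not generic.

The character table shows that, in a generic $\rho$, every Cartan subgroup fixes exactly one line. The nontrivial coset of the normalizer acts on this line by a sign, which equals the average of the character over that coset. For either type of Cartan subgroup, the coset consists of involutions, half split and half non-split. So the sign does not depend on the type. This is the mechanism behind the isogenies of Chen and of de Smit and Edixhoven [dSE].

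Let $e_p\in\mathbb Q[G_p]$ be the central idempotent of the generic representations, and let $e=\prod e_p$. These act on $J_X$ and $J_Y$ as commuting orthogonal projectors.

Let $\pi_p$ be a local component of a cuspidal representation. If its space of vectors of principal level $p$ contains a generic representation, then that space is irreducible. The automorphic decomposition of modular Jacobians therefore gives
$$eJ_X\ \sim\ \prod_{f\in\mathcal F/\mathrm{Gal}}A_f\ \sim\ eJ_Y. \tag{3}$$
Here $\mathcal F$ is a Galois-stable set of newforms of weight $2$, trivial character and level dividing $N^2$. Each factor occurs once. The isogenies are defined over ℚ, and they commute with $W$ and with the Hecke operators prime to $N$.

No $f\in\mathcal F$ has CM. Otherwise the CM character would ramify at some $p\mid N$, and the representation at $p$ would equal its quadratic twist.

Put $g=|\mathcal F|\le m$. The algebra of ℚ-endomorphisms of (3) is the Hecke algebra $\mathbb T=\prod K_f$. It consists of self-adjoint operators, and $\mathbb T\otimes\mathbb R=\mathbb R^{\mathcal F}$. Write $x_f$ for the $f$-component of a point $x$.

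On either curve, $x\mapsto|x_f|^2$ is the height of a canonically metrized nef real line bundle $H_f$ of degree $2$. Its archimedean curvature is $i\,\omega_f\wedge\bar\omega_f$, where $\omega_f$ is the $f$-eigendifferential with $\frac i2\int\omega_f\wedge\bar\omega_f=1$.

Finally, let $\mathcal O=j^*\mathcal O(1)$ with the Weil metric. Then $\mathcal O(x)=h(j(x))$ and $\mathcal O^2=0$.

## 4. Discs

**Lemma 1.** *Let $j_0\in\mathbb Q\setminus\{0,1728\}$. There are radii $r_v\le1$, almost all equal to $1$, such that $X$ and $Y$ split over $\mathbb C_v$ into disjoint sheets above $|j-j_0|_v<r_v$. At infinity they split above the disc of radius $2r_\infty$. The positive number $\kappa(j_0)=\sum_v\log(1/r_v)$ satisfies*
$$\kappa(j_0)\ll h(j_0)+N^3\lambda,\qquad\kappa(8000)\ll\lambda.$$

*Proof.* Put $\delta_v=\min(1,|j_0|_v,|j_0-1728|_v)$ and $r_\infty=\delta_\infty/2$. At a finite place $\ell$, it suffices to split each $X(p)$ with $p\mid N$. The geometric components of $X(p)$ have degree less than $p^3$, and they are étale over the disc of radius $\delta_\ell$.

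By Dwork and Robba [DR], such a cover of degree $d$ splits over radius $\delta_\ell/(2d)$, and over radius $\delta_\ell$ if $\ell>d$. This gives the first bound.

If $\ell\ne p$ and both $j_0$ and $j_0-1728$ are $\ell$-adic units, the integral model of $X(p)$ is étale there. It then splits over the whole residue disc. Now $8000=2^65^3$ and $8000-1728=2^77^2$. So for $j_0=8000$, the primes $2,5,7$ cost $O(\lambda)$, each $p\mid N$ costs $O(\log p)$, and the other primes cost nothing. ∎

For a point $x$ above $j_0$, let $\bar x$ be the divisor $x$ with the following Green functions: $\log^+(r_v/|j-j_0|_v)$ on the sheet through $x$, and $0$ elsewhere. By (2),
$$\bar x^2=-\kappa(j_0),\qquad \bar x\cdot\bar x'=0\quad\text{for distinct }x,x'\text{ above }j_0. \tag{4}$$
The mean value inequality on the sheet of radius $2r_\infty$ gives
$$|\omega_f/dj|\ll1/r_\infty\quad\text{on the sheet of radius }r_\infty. \tag{5}$$

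## 5. Heights of the curves

The use of Rankin–Selberg integrals in this setting goes back to Abbes and Ullmo [AU].

**Lemma 2.** *On either curve, $H_f\cdot\mathcal O\ll\lambda$. On $Y$, we have $H_f(P_0)\ll\lambda/|W|$.*

*Proof.* We first show that
$$\int\log^+|j|\;c_1(H_f)_\infty\ll\lambda. \tag{6}$$

Pull $\omega_f$ back to the full modular curve of level $N$. Write its translates under $\gamma\in G$ as $\phi_\gamma(\tau)\,d\tau$, where $\phi_\gamma=\sum_n a_\gamma(n)e^{2\pi in\tau/N}$. Put
$$\Psi=y^2\sum_\gamma|\phi_\gamma|^2,\qquad b(n)=\sum_\gamma|a_\gamma(n)|^2.$$
Then $\Psi$ is $\mathrm{SL}_2(\mathbb Z)$-invariant, and $\Psi\,dx\,dy/y^2$ is proportional to $j_*c_1(H_f)_\infty$.

Suppose $n\mid N^\infty$ and $(r,N)=1$. The Hecke relations give $a_\gamma(nr)=a_f(r)a_{\gamma'}(n)$, where $\gamma\mapsto\gamma'$ is a permutation of $G$ depending on $r$. Hence
$$D(s):=\sum_n\frac{b(n)}{n^{s+1}}=D_N(s)Z(s),\qquad Z(s)=\frac{\zeta^{(N)}(s)\,L^{(N)}(s,\operatorname{Ad}f)}{\zeta^{(N)}(2s)}.$$
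Here $D_N$ is the sum over $n\mid N^\infty$, and the superscript removes the Euler factors at $N$. The series $D_N$ has nonnegative coefficients, so $D_N(s)\le D_N(1)$ for $s>1$.

Let $E(\tau,s)$ be the Eisenstein series of level one, and take $s=1+1/\lambda$. Unfolding, and taking the residue at $1$, gives
$$\frac{\int\Psi\,E(\cdot,s)}{\int\Psi}=\frac3\pi\,\Gamma(s+1)\Big(\frac N{4\pi}\Big)^{s-1}\frac{D(s)}{\operatorname{Res}_1D}\ll\frac{Z(s)}{\operatorname{Res}_1Z}\ll\lambda\,\frac{L(s,\operatorname{Ad}f)}{L(1,\operatorname{Ad}f)}.$$
The last step uses $\sum_{p\mid N}1/p\le1$.

Since $f$ has no CM, the zeros of $L(\cdot,\operatorname{Ad}f)$ are at distance $\gg1/\lambda$ from $1$. This is the theorem of Goldfeld, Hoffstein and Lieman [GHL] together with the classical zero-free region [IK, Chapter 5]. The Hadamard factorization then gives $L'/L\ll\lambda$ on $[1,s]$. So the last quotient is $O(1)$. On the standard fundamental domain, $\log^+|j|\ll y\ll E(\tau,s)$. This proves (6).

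At a finite place, the Tate curve shows that $\{|j|_v>1\}$ is a union of open discs. By (T2), $c_1(H_f)_v$ has no mass there. Also $H_f$ has height zero at the cusps. Apply (2) to the section of $\mathcal O$ vanishing above $\infty$. It shows that $H_f\cdot\mathcal O$ equals the integral in (6).

Comparing with the section vanishing above $8000$ gives
$$\sum_{j(y)=8000}H_f(y)=\sum_v\int\log|j-8000|_v\,c_1(H_f)_v\ll\lambda,$$
because the finite places contribute nonpositive terms. The terms on the left are nonnegative, and the $|W|$ points $wP_0$ contribute equally. ∎

Let $M$ have degree $d$ on either curve. Applying (T1) to $M-(d/\deg j)\mathcal O$ gives
$$M^2\le\frac{2d}{\deg j}\,M\cdot\mathcal O. \tag{7}$$

**Lemma 3.** *Let $P\in X(\mathbb Q)$ have $h=h(j(P))\ge N^{12}$. Then $|P_f|^2\asymp h/m$ for every $f\in\mathcal F$.*

*Proof.* The bundles $M=H_f-(2/m)\mathcal O$ and $M'=\bar P-\mathcal O/m$ have degree zero.

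At finite places, the Green functions of $\bar P$ integrate to $0$ against $c_1(H_f)$ and $c_1(\mathcal O)$. At infinity these integrals are $O(1)$, by (5) and because $c_1(\mathcal O)$ is the pullback of the uniform measure on the unit circle. So (2), (4) and Lemmas 1 and 2 give
$$M\cdot M'=|P_f|^2-2h/m+O(1),\qquad -M'^2\ll h.$$
Since $H_f^2\ge0$, we also have $-M^2\ll\lambda/m$. Cauchy–Schwarz now gives
$$|P_f|^2=2h/m+O\big(1+\sqrt{\lambda h/m}\big).\qquad∎$$

## 6. The height of the CM point

**Proposition 4.** $|eP_0|^2\gg\lambda$.

*Proof.* Fix $w\ne1$ in $W$. Put $P_1=wP_0$, $D=P_0-P_1$ and $z=j-8000$.

At each place $v$, let $g_v$ be a Néron function for $D$ on the analytic curve, taken in Berkovich's sense if $v$ is finite. It is harmonic outside $D$. The local decomposition of the height [Gr] reads
$$|D|^2=-\sum_va_v,\qquad a_v=\lim_{y\to P_0}(g_v+\log|z|_v)-\lim_{y\to P_1}(g_v-\log|z|_v).$$
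We bound each $a_v$ from above.

*Step 1: the infinite place.* Let $g^0$ equal $\mp\log|z|$, multiplied by a fixed smooth cutoff, on the sheets through $P_0$ and $P_1$. Put $\mu=dd^cg^0+\delta_D$ and $\varphi=g_\infty-g^0$. Then $dd^c\varphi=-\mu$, and
$$a_\infty=\int\varphi\,\mu+\int g^0\mu.$$
The second integral is an absolute constant. So is the $L^2$ norm of the density of $\mu$ with respect to hyperbolic measure. Selberg's spectral gap of $3/16$ then bounds the first integral. Thus $a_\infty\le O(1)$.

*Step 2: paths at a finite place.* For $0<r\le1$, let $\xi_r$ be the Berkovich point of the disc $|z|_v\le r$. Then $\xi_1$ is the Gauss point of the $j$-line. Lift this segment to paths starting at $P_0$ and $P_1$. Let $\eta_0,\eta_1$ be their endpoints, and let $d_0(r),d_1(r)$ be the local degrees of $j$ along them.

The length element on the $i$-th path is $dr/(r\,d_i(r))$. The function $g_v$ is the potential of a unit current from $P_0$ to $P_1$, so its slopes are at most $1$ in absolute value. Hence
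$$a_v\le g_v(\eta_0)-g_v(\eta_1)-\sum_{i=0,1}\int_0^1\Big(1-\frac1{d_i(r)}\Big)\frac{dr}r. \tag{8}$$

*Step 3: the endpoints.* Each $\eta_i$ is the boundary of an open disc of $\{|j|_v>1\}$, which contains a cusp $c_i$. The harmonic function $g_v$ is constant on that disc. Choose a function $u$ over $\mathbb Q(\zeta_N)$ with $\operatorname{div}u=M(c_0-c_1)$, where $M\ge1$. By the symmetry of Néron's local pairing,
$$g_v(\eta_0)-g_v(\eta_1)=-M^{-1}\log|u(P_0)/u(P_1)|_v.$$
If $v\nmid N$, good reduction shows that $|u|_v$ is constant on $\{|j|_v\le1\}$. So $a_v\le0$.

Now let $v=p$ divide $N$. Pull $u$ back to a geometric component of $X(N)$. Its degree $\delta$ over $Y$ is at most $\frac12\prod_{q\mid N}2(q+1)$.

This component has a regular model over $\mathbb Z_p^{\rm unr}[\zeta_p]$ whose special fibre is reduced, with $p+1$ components $F_i$. Every $F_i$ passes through every supersingular point [KM, Theorem 13.7.6]. The number of supersingular points is
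$$S=\frac{p-1}{24}\,|\mathrm{SL}_2(\mathbb Z/(N/p))|\ \ge\ \delta.$$

Let $b_i$ be the order of $u$ along $F_i$, and choose $i$ with $b_i$ maximal. The horizontal zeros of $u$ have total degree at most $M\delta$. Intersecting $\operatorname{div}u$ with $F_i$ therefore gives
$$S\,(b_{\max}-b_{\min})\le\sum_{l\ne i}(b_i-b_l)\,F_l\cdot F_i\le M\delta.$$
The horizontal part of $\operatorname{div}u$ is cuspidal. So $\log|u|_p$ varies by at most $(b_{\max}-b_{\min})\log p/(p-1)$ on $\{|j|_p\le1\}$. Hence
$$|g_p(\eta_0)-g_p(\eta_1)|\le\frac{\log p}{p-1}.$$

*Step 4: wild ramification.* Kronecker's congruence for the modular polynomial gives
$$\Phi_p(8000+Z,\,8000+z)\equiv(Z-z^p)(Z^p-z)\pmod p.$$
Let $p^{-1/2}<r<1$ with $r\notin p^{\mathbb Q}$. At $\xi_r$, the Newton polygon shows that there is a root with $|Z|=r^{1/p}$. So some point of $X_0(p)$ above $\xi_r$ has local degree divisible by $p$.

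The same then holds for every point above $\xi_r$ of the Galois cover $X(p)$. A Cartan normalizer has order prime to $p$, so it also holds for the quotient of $X(p)$ by that normalizer, and hence for $Y$. Thus $d_i(r)\ge p$ for almost all $r$ in this interval. By (8),
$$a_p\le\frac{\log p}{p-1}-\Big(1-\frac1p\Big)\log p\le-\frac12\log p.$$

Summing over all places gives $|D|^2\ge\lambda/2-O(1)$. Since $|D|\le2|P_0|$, we obtain $|P_0|^2\ge\lambda/8-O(1)$.

*Step 5: the non-generic part.* Divisors supported above $j=8000$ form a permutation representation of $G$. Give it the norm $\|\sum n_yy\|^2=\sum n_y^2$. By (T1) and (4), a divisor of degree zero in this space has Néron–Tate height at most $\kappa(8000)\|\cdot\|^2$.

The stabilizer $S_p$ of $P_0$ in $G_p$ is a Cartan subgroup or its normalizer. Therefore
$$\|(1-e_p)P_0\|^2=\sum_{\rho\text{ non-generic}}\frac{\dim\rho\cdot\dim\rho^{S_p}}{[G_p:S_p]}\ll\frac1p.$$
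Subtracting the average of the fibre makes the degree zero and does not increase the norm. That average is ℚ-linearly equivalent to $j^*(\infty)/m_Y$. Hence
$$|(1-e)P_0|^2\le\sum_{p\mid N}|(1-e_p)P_0|^2\ll\lambda\sum_{p\mid N}\frac1p\le c\lambda.$$
For small $c$, the proposition follows. ∎

Together with Lemma 2, this gives $g\gg|W|$. In particular $g\ge2$.

## 7. Dyson's lemma

The following is a form of Vojta's Dyson lemma. The proof follows ideas of Esnault–Viehweg and Nakamaye.

**Lemma 5.** *Let $D$ be an effective divisor on $(Y\times X)_{\mathbb C}$. Put $D_1=D\cdot(Y\times x)$ and $D_2=D\cdot(y\times X)$.*

*Let $(y_i,x_i)$, $1\le i\le l$, be points with distinct first coordinates and distinct second coordinates. Let $t_1\le D_1$ and $t_2\le D_2$ be positive integers.*

*Suppose that at each point, in local parameters $u$ on $Y$ and $v$ on $X$, every monomial $u^av^b$ in an equation of $D$ satisfies $a/t_1+b/t_2\ge1$. Then*
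$$l\,t_1t_2\le D^2+(2g_Y+l)D_2^2,$$
*where $g_Y$ is the genus of $Y$.*

*Proof.* Blow up above the given points until the ideals $(u^{t_1},v^{t_2})$ together become $\mathcal O(-\mathcal E)$. Then $\mathcal E^2=-l\,t_1t_2$. The monomials in the hypothesis are integral over these ideals. So, suppressing pullbacks, $D'=D-\mathcal E$ is effective.

Let $F$ be the class of $y\times X$, and put $\delta=(2g_Y+l)D_2$. We claim that $D'+\delta F$ has nonnegative degree on every component $\Gamma$ of $D'$.

If $\Gamma$ is exceptional, then $-\mathcal E\cdot\Gamma\ge0$. If $\Gamma$ is the strict transform of a fibre, that fibre contains at most one of the given points. So $D'\cdot\Gamma$ is at least $D_1-t_1$ or $D_2-t_2$.

Otherwise, $\Gamma$ has multiplicity $\epsilon\le D_2$ in $D$. Differentiate a local equation $\phi$ of $D$ exactly $\epsilon$ times along $Y$. This gives a nonzero section of
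$$\mathcal O(D)\otimes\Omega_Y\Big(\sum y_i\Big)^{\otimes\epsilon}$$
on the normalization of $\Gamma$. Near a given point, the section is $(u^\epsilon\partial_u^\epsilon\phi)(du/u)^\epsilon$, and its monomials all occur in $\phi$. So it has at least $\mathcal E\cdot\Gamma$ zeros. This proves the claim.

Hence $0\le(D'+\delta F)\cdot D'=D^2-l\,t_1t_2+\delta D_2$. ∎

## 8. Proof of Theorem B

Suppose that $h=h(j(P))>N^{12}$. Put
$$R=\sqrt{\lambda h/m}\ \ge\ \sqrt\lambda\,N^5.$$

### Step 1: aligning the points

Let $\theta_0:J_Y\to eJ_X$ be the projector $e$ followed by the isogeny (3). For $\theta\in(\mathbb T\otimes\mathbb R)\theta_0$, let $\theta_f^2$ be the eigenvalue of $\theta^\dagger\theta$ on $f$. Put $\sigma=\sum_f\theta_f^2$.

If $(P_0)_f\ne0$, then by (T4) the $f$-component of $J_X(\mathbb Q)\otimes\mathbb R$ is a line. It contains both $\theta_0(P_0)_f$ and $P_f$. Choose $\theta$ with $|\theta_f|=|(P_0)_f|/|eP_0|$, and with signs making each $\langle\theta(P_0)_f,P_f\rangle$ nonnegative. Then $\sigma=1$. By Lemma 3 and Proposition 4,
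$$\langle\theta P_0,P\rangle\ge|eP_0|\min_f|P_f|\gg R.$$
After a small perturbation, we may take $\theta\in\mathbb T\theta_0$ with
$$1\le\sigma\le2,\qquad\langle\theta P_0,P\rangle\ge c_1R,$$
where $c_1>0$ is absolute.

On $Y\times X$, let $H,H',L$ be the canonically metrized ℚ-line bundles with heights
$$|\theta y|^2,\qquad|ex|^2,\qquad\langle\theta y,x\rangle.$$
Thus $H=\sum\theta_f^2H_f$ comes from $Y$ and has degree $2\sigma$. Likewise $H'=\sum H_f$ comes from $X$ and has degree $2g$.

Write $[H^2]$ and $[H'^2]$ for their arithmetic self-intersections on the curves. By Lemmas 2 and 3 and by (7),
$$[H^2]\ll\frac\lambda m,\qquad[H'^2]\ll\frac{g^2\lambda}m,\qquad H(P_0)\ll\frac\lambda{|W|},\qquad H'(P)\ll\frac{gh}m. \tag{9}$$

The bundle $L$ has degree zero on both families of fibres. Its Deligne pairing with itself along $X$ is $-H$. To see this, form the same pairing for the universal bundle on $J_X\times X$. The result is multiplied by $4$ under $[2]^*$, so it is canonically metrized, and by (T1) its height is $-|\cdot|^2$.

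Consequently the geometric self-intersection of $L$ is $-2\sigma$. On the product we have the arithmetic intersection numbers
$$HL^2=-[H^2],\qquad H^2H'=2g[H^2],\qquad H^3=H^2L=0. \tag{10}$$

Since $H+H'\pm2L$ are nef, every triple product of $H,H',L$ has absolute value
$$\ll(H+H')^3=6g[H^2]+6\sigma[H'^2]\ll N^3. \tag{11}$$

### Step 2: a small section

Let $\Lambda$ be a large absolute integer, chosen below before $c$. Choose a rational $\alpha$, and define $\varepsilon$ and $\beta$, by
$$\frac{\Lambda R}\lambda\le\alpha\le\frac{2\Lambda R}\lambda,\qquad\varepsilon=\frac{\Lambda^2}m,\qquad\beta=\frac{1+\varepsilon}{4g\alpha}.$$
Then $\alpha\ge1$, and $\varepsilon\le1$ for small $c$. Put
$$V=\alpha H+\beta H'-L.$$
Its geometric self-intersection is $2\sigma\varepsilon$, and its degrees on the fibres are positive. By Riemann–Roch, $h^0(nV)\ge(\varepsilon+o(1))n^2$.

Write $V=A-B$, where
$$A=\alpha H+\frac{H'}{4\alpha}-L,\qquad B=\Big(\frac1{4\alpha}-\beta\Big)H'.$$
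The bundle $A$ is nef, being the canonically metrized bundle with height $|2\alpha\theta y-ex|^2/(4\alpha)$. The bundle $B$ is nef because $g\ge2$.

Expand $A^3-3A^2B$. All terms other than those in (10) have bounded coefficients. So (9)–(11) give
$$A^3-3A^2B=(6g\alpha^2\beta-3\alpha)[H^2]+O(N^3)\ge-O\Big(\frac{\alpha\lambda}m+N^3\Big).$$

Apply (T3) and Minkowski's theorem. For large divisible $n$, there is a nonzero section $s$ of $nV$ over ℚ with
$$\frac1n\sum_v\log\|s\|_{v,\sup}\le O\Big(\frac{\alpha\lambda/m+N^3}\varepsilon\Big)=O\Big(\frac R\Lambda+N^5\Big). \tag{12}$$

### Step 3: the section vanishes to high order

The height of $V$ is the same at all points $(wP_0,wP)$, because $\theta$ commutes with $W$. By (9),
$$-V(wP_0,wP)\ge c_1R-O\Big(\frac{\Lambda R}{|W|}+\frac R\Lambda\Big). \tag{13}$$

Expand $s$ at such a point in the parameters $j-8000$ on $Y$ and $j-j(P)$ on $X$. Among the exponent pairs $(a,b)$ that occur, take one minimizing $a\kappa(8000)+b\kappa(j(P))$. Its coefficient is a well-defined nonzero rational element of the fibre of $nV$. The sum of the logarithms of its norms is $-nV(wP_0,wP)$.

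Estimate these norms by Cauchy's inequality on the products of the discs of Lemma 1. At finite places, (T2) provides a frame of constant norm.

At infinity, (5) shows that the integrals of each $\omega_f$ along radii of the discs are $O(1)$. So the displacements of $\theta y$ and $ex$ have squared lengths $O(1)$ and $O(g)$. By (T2), there is a frame whose logarithmic norm varies by
$$O\big(n(\alpha+\beta g+\sqrt g)\big)=O\big(n(\alpha+N)\big).$$

Therefore
$$-nV(wP_0,wP)\le\sum_v\log\|s\|_{v,\sup}+a\kappa(8000)+b\kappa(j(P))+O\big(n(\alpha+N)\big).$$
Combine this with (12), (13) and $N^5\le R/\sqrt\lambda$. We obtain
$$\frac{a\kappa(8000)+b\kappa(j(P))}{nR}\ge c_1-O\Big(\frac1\Lambda+\frac\Lambda{|W|}+\frac\Lambda\lambda+\frac1{\sqrt\lambda}\Big).$$

Choose first $\Lambda$ large and then $c$ small, so that the right side is at least $c_1/2$. By Lemma 1, there is an absolute $c_2\in(0,1]$ such that
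$$a\lambda+bh\ge c_2nR$$
for every exponent pair occurring in $s$ at any of the points $(wP_0,wP)$.

### Step 4: the contradiction

Apply Lemma 5 to $D=\operatorname{div}s$ at these $|W|$ points, with
$$t_1=\lfloor c_2nR/\lambda\rfloor,\qquad t_2=\lfloor c_2nR/h\rfloor.$$
The coordinates of the points are distinct because $W$ acts freely on both fibres. We have $D_1=2\sigma\alpha n\ge t_1$. Also $D_2=n(1+\varepsilon)/(2\alpha)$, so for $m\ge4\Lambda$,
$$t_2\le\frac{n\lambda}{mR}\le\frac{n\lambda}{4\Lambda R}\le D_2\le\frac{n\lambda}R.$$

As $n\to\infty$, we have $t_1t_2\sim c_2^2n^2/m$. Also $D^2\le4\Lambda^2n^2/m$. Multiplying the conclusion of Lemma 5 by $m/n^2$ gives
$$c_2^2\,|W|\le4\Lambda^2+O(N^2m^2\lambda/h)=4\Lambda^2+O(1).$$
This contradicts $|W|\ge1/c$ for small $c$. Theorem B is proved. ∎

## 9. Proof of Theorem C

We use Baker's method with modular units, following Bilu and [BS, BBM]. The new step is to use all the units at once to eliminate all but three logarithms.

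Put $n=(p-1)/2$, $\zeta=e^{2\pi i/p}$ and $K=\mathbb Q(\zeta)$. Let $P$ be an integral point. We may assume that $h=\log|j(P)|\ge p^9$.

Index the Siegel functions $\mathfrak g_x$ of level $p$ by $x\in\mathbb F_{p^2}^\times$. For $a\in\mathbb F_p^\times/\pm1$, put
$$u_a=\prod_{\operatorname{Norm}x=\pm a}\mathfrak g_x^{12p}.$$
We recall the following standard facts [KuL, BBM].

* The $u_a$ are functions on $X_{ns}^+(p)$ over $K$ with cuspidal divisors. Galois permutes them, and any $n-1$ of them are multiplicatively independent modulo constants.
* The $u_a^{\pm1}$ are integral over $\mathbb Z[1/p][j]$. Hence $u_a(P)$ is a $p$-unit of $K$.
* Let $t=q^{1/p}$ be the parameter at the cusp nearest to $P$, so that $|t(P)|\ll e^{-h/p}$. Then $\mathfrak g_x^{12p}$ is a cyclotomic $p$-unit of height $O(p)$, times $t^{O(p^2)}$, times a product of factors $(1-\zeta^{l}t^i)^{12p}$. Each $i\ge1$ occurs at most twice.

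Let $\gamma(u)$ denote the leading coefficient of $u$ at this cusp. The numbers $1-\zeta^l$, $1\le l\le n$, form a basis of the $p$-units tensored with ℚ. Modulo torsion, their index is the class number of $K\cap\mathbb R$, which is $p^{O(p)}$.

All conjugates of $u_a(P)/\gamma(u_a)$ have logarithmic absolute value $O(p^2h)$. Regulators are bounded below by an absolute constant. So Cramer's rule shows that the coordinates of $u_a(P)/\gamma(u_a)$ in this basis have a common denominator $p^{O(p)}$, and numerators at most $hp^{O(p)}$ in absolute value.

Consider $u=\prod u_a^{b_a}$, where $a$ runs over $n-1$ of the indices. Require that $u$ have order zero at the cusp, and that all but the first three coordinates of $u(P)/\gamma(u)$ vanish. These are $n-2$ linear equations in $n-1$ unknowns. So there is a nonzero integer solution with $|b_a|\le B$, where $\log B\asymp p^2\log h$.

The resulting $u$ is nonconstant, and
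$$\log(u/\gamma(u))=\sum_{i\ge1}c_it^i.$$
Here $ic_i\in\mathbb Z[\zeta]$, and all its conjugates are $O(Bp^3i^2)$. Let $\xi$ be the value of this series at $P$. Then $|\xi|\ll Bp^3|t(P)|$. Also $\operatorname{Re}\xi$ is a rational linear form in the three numbers $\log|1-\zeta^l|^2$, $l=1,2,3$, with coefficients of height $O(\log B)$.

If $\operatorname{Re}\xi\ne0$, apply Matveev's theorem [Mat] to these three numbers. They have bounded height and lie in a field of degree less than $p$. It gives
$$-\log|\xi|\le O(p^5\log p\,\log B).$$

If $\operatorname{Re}\xi=0$, then all coordinates vanish, so $e^\xi$ is a root of unity in $K$. Either $|\xi|\ge\pi/p$, and the same bound holds, or $\xi=0$.

Suppose $\xi=0$. The differential $du/u$ has at most $n$ poles, all simple, so it has $O(p^2)$ zeros. The first nonzero $c_i$ therefore has $i\ll p^2$. Taking norms gives $|c_i|\ge B^{-O(p)}$. This term must cancel the rest of the series, so $|t(P)|\ge B^{-O(p)}$.

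In every case,
$$h/p\ll p^5\log p\,\log B\ll p^7\log p\,\log h.$$
Hence $h\ll p^9$. ∎

## 10. Proof of Theorem A

**Proposition 6.** *Let $S$ be a nonempty set of exceptional primes greater than $37$. If the characters $\chi_p$, $p\in S$, generate a group of order $2^r$, then $|S|\ll r$.*

*Proof.* Note that $r\ge1$. Put $k=r+\lceil\log_2(1/c)\rceil$. Remove from $S$ the $O(r)$ primes below $k/c$. If fewer than $k$ primes remain, we are done.

Otherwise, let $N$ be the product of the $k$ smallest remaining primes. Let $U$ be the image of $(\chi_p)_{p\mid N}$. It has order at most $2^r$, and it contains $(-1,\dots,-1)$ because the characters are odd.

The curve $E$ defines a rational point of $X_U(N)$, so Theorem B gives $h(j_E)\le N^{12}$. By (1), the product of the other remaining primes is $O(N^{36})$. Each of them exceeds $N^{1/k}$, so there are $O(k)$ of them. ∎

**Lemma 7.** *Let $p>37$ be exceptional and let $\ell\ge5$. If $\chi_p$ ramifies at $\ell$, then $E$ has type III or III\* at $\ell$. If $p\equiv1\pmod4$, the converse also holds.*

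*Proof.* The argument is in the style of [Se]. Types III and III\* are exactly the cases of potentially good reduction with semistability defect $4$.

First let $\ell\ne p$. The image of inertia lies in $\mathrm{SL}_2(\mathbb F_p)$ and has order prime to $p$. If the reduction is potentially multiplicative, the image is therefore contained in $\{\pm1\}$. Otherwise it is cyclic of order equal to the defect, which is $1,2,3,4$ or $6$.

Elements of $C_p^+\setminus C_p$ have trace zero, so those of determinant $1$ have order $4$. The group $C_p\cap\mathrm{SL}_2$ has order $p+1$, so it has no element of order $4$ when $p\equiv1\pmod4$. Both assertions follow.

Now let $\ell=p$. The reduction is potentially supersingular. Otherwise, over an extension with ramification index at most $6$, inertia would contain an element with eigenvalues $1$ and $a\in\mathbb F_p^\times$, where $a^2\ne1$. Its square could not lie in $C_p$. In particular, types III and III\* do not occur at $p$ when $p\equiv1\pmod4$, since $j=1728$ is then ordinary.

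Suppose the defect at $p$ is not $4$. After a quadratic twist, $E$ has good reduction over an extension with ramification index $1$ or $3$. By Raynaud's theorem on tame inertia [Ra], the ratio of the two inertia characters over this extension is $\psi^b$. Here $\psi$ has order $p\pm1$, and $b$ is odd with $|b|\le3$.

So the projective image of inertia at $p$ has order greater than $2$. The image of inertia is tame, hence cyclic, and a generator outside $C_p$ would have projective order $2$. Thus $\chi_p$ is unramified at $p$. ∎

We can now prove Theorem A, ignoring the twelve primes up to $37$.

1. Let $p,p'\equiv1\pmod4$ be exceptional. By Lemma 7, $\chi_p\chi_{p'}$ is an even quadratic character unramified outside $6$. There are four such characters. So Proposition 6 applies with $r\le3$.

2. By Lemma 7, every $\chi_p$ is unramified outside $2$, $3$ and the $\nu(E)$ primes of type III or III\*. So Proposition 6 applies with $r\le\nu(E)+3$.

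3. Let $p$ be the least exceptional prime greater than $37$, if there is one. By Theorem C and (1), the product of all exceptional primes greater than $37$ is $O(p^{27})$. Each is at least $p$, so there are $O(1)$ of them. ∎
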